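\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=2.5em,itemsep=0.25em}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Met}{\operatorname{Met}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\R}{\mathbb R}
\newcommand{\LL}{\mathcal L}

\title{Generic Type I singularities of the Ricci flow}
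\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for a generic initial metric on a closed manifold of any dimension, a Type~I Ricci flow cannot converge after rescaling to a linearly unstable shrinker, and cannot converge to nonflat shrinkers at two different singular points. Nothing is assumed about the geometry of the shrinkers at infinity. In particular, a generalized cylinder is a tangent flow of a generic Type~I flow only if its Einstein factor is linearly stable.
\end{abstract}

\begingroup\small\tableofcontents\endgroup

\section{Introduction}

A Ricci flow that becomes singular in finite time looks, after rescaling, like a shrinking soliton. In high dimensions these models are too numerous to classify: every closed positive Einstein manifold $N$ contributes the generalized cylinders $N\times\R^d$. It has long been expected that a generic flow sees few of them, because a singularity modeled on a linearly unstable shrinker should be destroyed by a small change of the initial metric. This expectation motivates the stability theory begun by Cao--Hamilton--Ilmanen~\cite{CHI}.

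For mean curvature flow of hypersurfaces, the corresponding program was developed by Colding--Minicozzi~\cite{CM12,CM21}. Chodosh--Choi--Mantoulidis--Schulze~\cite{CCMS} and Sun--Xue~\cite{SX} removed unstable compact and asymptotically conical singularities by perturbing the initial data. Sz\'ekelyhidi~\cite{Sz} and Daniels-Holgate--Hershkovits--Sz\'ekelyhidi~\cite{DHS} proved that generic singularities in $\R^3$ are isolated. Much of this theory rests on the avoidance principle, which has no counterpart for Ricci flow.

For Ricci flow, Kr\"oncke~\cite{Kro} proved that unstable compact shrinkers are dynamically unstable. Stolarski~\cite{Sto} produced closed flows with prescribed asymptotically conical singularities by tuning the unstable modes. Convergence of the rescaled flow to a single model is now known in three large classes. Chan--Ma--Zhang~\cite{CMZ} treated compact shrinkers and Li--Yan--Zhang~\cite{LYZ} asymptotically conical ones. Li~\cite{Li} treated all generalized cylinders and their free finite quotients, following the work of Colding--Minicozzi~\cite{CM25}, Fang--Li~\cite{FL} and Bamler--Lai~\cite{BL} on round cylinders. These results leave open which limits occur for generic initial metrics. Here we prove that, for Type~I flows, only stable ones do.

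Let $M^n$ be closed and connected, and let $\Met(M)$ be its space of metrics with the $C^\infty$ topology. For $g\in\Met(M)$, let $g(t)$, $0\le t<T=T(g)$, be the maximal Ricci flow starting at $g$. It is \emph{Type~I} if $T<\infty$ and $(T-t)|\Rm|$ is bounded. In this case, by Naber~\cite{Nab} and Enders--M\"uller--Topping~\cite{EMT}, for every $x\in M$ and $\tau_i\downarrow0$ a subsequence of
\[
 \bigl(M,\tau_i^{-1}g(T-\tau_i),x\bigr)
\]
converges smoothly to a \emph{shrinker} $(X,\bar g,f)$, that is, a complete manifold with
\begin{equation}\label{eq:shrinker}
 \Ric+\nabla^2f=\tfrac12\bar g,\qquad \mathrm R+|\nabla f|^2=f.
\end{equation}
We identify $X$ with its self-similar flow and call it a \emph{tangent flow} at $x$. The flow is \emph{modeled on $X$ at $x$} if $X$ is nonflat and every tangent flow at $x$ is isometric to $X$. Two points $x,x'$ define the \emph{same singular point} if $d_{g(t)}(x,x')\to0$ as $t\uparrow T$.

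On symmetric two-tensors, put
\[
 \LL h:=\Delta h-\nabla_{\nabla f}h+2\Rm(h),\qquad \Div_fh:=\Div h-h(\nabla f,\cdot).
\]
Split $X=X_0\times\R^d$ with $d$ maximal. We call $X$ \emph{linearly stable} if, on $X_0$ and in the weighted space $L^2(e^{-f})$, the operator $\LL$ is nonpositive on the $\Div_f$-free tensors orthogonal to $\Ric$. For compact $X_0$ this is linear stability for Perelman's $\nu$-entropy~\cite{CHI,CZ}.

A subset of $\Met(M)$ is \emph{negligible} if it is contained in a countable union of closed sets, each of which meets every translate of some finite-dimensional space of tensors in a Lebesgue null set. Such closed sets are nowhere dense. Thus the complement of a negligible set is residual, and it is also prevalent in the sense of~\cite{HSY}.

\begin{theorem}[Generic Type I singularities]\label{thm:main}
There is a negligible set $\mathcal N\subset\Met(M)$ such that every Type~I Ricci flow with initial metric outside $\mathcal N$ has the following properties.
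\begin{enumerate}
\item If it is modeled on a shrinker $X$ at some point, then $X$ is linearly stable.
\item Any two points at which it is modeled on shrinkers define the same singular point.
\end{enumerate}
\end{theorem}

In the three classes above, the uniqueness theorems allow us to assume information about only one tangent flow.

\begin{corollary}\label{cor:main}
Let $g\in\Met(M)\setminus\mathcal N$.
\begin{enumerate}
\item Every smooth compact tangent flow at the first singular time is linearly stable.
\item Suppose that the flow is Type~I. Every nonflat tangent flow that is asymptotically conical, or a free finite quotient of a generalized cylinder, is linearly stable, and at most one singular point has such a tangent flow.
\end{enumerate}
\end{corollary}

For example, let $N$ be a product of two positive Einstein manifolds, or a positive K\"ahler--Einstein manifold with $h^{1,1}\ge2$. Then $N$ is unstable~\cite{CHI}, so no $N\times\R^d$ is a tangent flow of a generic Type~I flow.

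Theorem~\ref{thm:main} does not settle the expectation in full. It says nothing about Type~II flows, or about points with more than one tangent flow, if such points exist. It also does not exclude models such as $\mathbb{CP}^2$, whose instability is of higher order.

The main difficulty is the Euclidean factor. After a perturbation, the singular point may move along $\R^d$ by a distance much larger than the scale at which an unstable mode becomes visible. It is therefore not enough to destroy the singularity at one point. Moreover, the tensors $\Ric$ and $y_j\Ric$, where the $y_j$ are the Euclidean coordinates, have eigenvalues $1$ and $1/2$ even when $X$ is stable. Finally, a perturbed flow may become singular earlier somewhere else, so we cannot differentiate along a family of flows down to small scales.

We compare only flows that do have the given singularity, and we estimate the volume of the set of their parameters. Let $E$ be the span of the $\Div_f$-free eigentensors of $\LL$ with positive eigenvalue. Consider a family of dimension $\dim E$, in which the proposed singular time is one of the parameters. At time $\tau$ before the singularity there are about $\tau^{-d/2}$ possible positions for the singular point. The parameters whose flows stay near $X$ at a given position have volume at most about $\tau^{\Tr(\LL|_E)}$. If a positive measure of initial metrics had the singularity, the total volume would be at least a multiple of $\tau$. Hence $\Tr(\LL|_E)\le1+d/2$, and this inequality says exactly that $X$ is stable.

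This count is analogous to the volume estimate of Bowen--Ruelle~\cite{BR} for hyperbolic sets. Reaching the unstable directions from the initial time by backward uniqueness is a classical device for parabolic equations~\cite{Hen}. The use of parabolic rescaling to recover a comparison region lost by localization is familiar from~\cite{FL,BL,Li}. Here the two flows are compared with each other, on a ball whose radius depends on their distance. They need to resemble $X$ only on a ball of fixed radius, which is why no asymptotic hypothesis enters. We fix the gauge by a single frame, normalized by finitely many distance measurements.

The paper is organized as follows. Section~\ref{sec:model} develops the linear theory and the coordinates near a shrinker. Section~\ref{sec:step} compares two flows over one rescaling step. Section~\ref{sec:volume} proves the volume estimate and the main results.

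\section{Linear theory and coordinates near a shrinker}\label{sec:model}

\subsection{Controlled flows and models}
Fix $K\ge1$. A Ricci flow $g(t)$, $-2\le t<0$, on $M$ is \emph{controlled} if
\[
 |\Rm|\le K/|t|,\qquad \inj g(t)\ge\sqrt{|t|}/K.
\]
By Shi's estimates, all curvature derivatives of such flows are uniformly bounded on compact subintervals of $[-1,0)$. We use three standard consequences.
\begin{enumerate}[label=\textup{(P\arabic*)},leftmargin=3em]
\item For $-1\le t<0$, one has $d_{g(-1)}\le d_{g(t)}+C(n,K)$. This follows by integrating \cite[Lemma~8.3(b)]{Per}.
\item Let $g_i(t)$ be controlled, and let $\iota_i$ be embeddings of exhausting domains of a complete $(X,\bar g)$ with $\iota_i^*g_i(-1)\to\bar g$ smoothly. Then $\iota_i^*g_i(t)$ converges smoothly on compact subsets of $X\times[-1,0)$ to the complete bounded-curvature flow starting at $\bar g$. Indeed, integrating the evolution of the connection gives bounds of all orders, and \cite[Theorem~1.1]{ChenZhu} identifies every limit.
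\item For every $x$ there is a smooth function $\rho$ with $|\rho-d_{g(-1)}(x,\cdot)|\le1$, whose $g(t)$-derivatives of positive order are uniformly bounded on compact subintervals of $[-1,0)$.
\end{enumerate}

A \emph{model} is a nonflat shrinker $(X,\bar g,f)$ with $|\Rm|\le K$ and $\inj\ge1/K$, together with a minimum point $o$ of $f$. Put $r:=d(o,\cdot)$. By \cite[Lemma~2.1]{HM},
\[
 \tfrac14(r-5n)_+^2\le f\le\tfrac14(r+\sqrt{2n})^2.
\]
We can therefore fix $D=D(n,K)$ such that, on every model,
\begin{equation}\label{eq:D}
 \{f\le\sup\mathrm R\}\subset B(o,D-1).
\end{equation}
Write $X=X_0\times\R^d$ with $d$ maximal, so that $f=f_0+|y|^2/4$. Every function with vanishing Hessian on $X_0$ is constant. Hence every isometry of $X$ preserves the splitting and the function $f_0$.

Let $\vartheta_a$ be translation by $a\in\R^d$, and let $\phi_s$ be the flow of $\nabla f$, which fixes $o$. The self-similar flow is
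\[
 \bar g(-e^{-s})=e^{-s}\phi_s^*\bar g.
\]
It also satisfies (P1) and (P3). Unless further dependence is indicated, constants depend only on $n$, $K$ and the models under consideration.

\begin{lemma}\label{lem:basepoint}
Suppose that a Type~I flow is modeled on $X$ at $x$. Every pointed limit $(X,\bar g,x_\infty)$ of its rescalings at $x$ satisfies $f_0(x_\infty)\le\sup\mathrm R$.
\end{lemma}
\begin{proof}
By (P2), $(X,\bar g,x_s)$ with $x_s:=\phi_s(x_\infty)$ is also such a limit for every $s\ge0$. Since $\frac{d}{ds}f_0(x_s)=(f_0-\mathrm R)(x_s)$, failure of the assertion would give $|\nabla f_0|(x_s)\to\infty$. The Hessians of
\[
 \bigl(f_0-f_0(x_s)\bigr)/|\nabla f_0|(x_s)
\]
would then tend to zero uniformly. Together with the Euclidean coordinates, these functions would split off $\R^{d+1}$ from a limit of $(X,\bar g,x_s)$. By a diagonal argument that limit is a tangent flow at $x$, so it is isometric to $X$. This contradicts the maximality of $d$.
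\end{proof}

\subsection{The unstable space}
Fix a model. The embedding $H^1(e^{-f})\subset L^2(e^{-f})$ is compact~\cite{ChengZhou} and the curvature is bounded. Thus $\LL$ is self-adjoint and bounded above, with discrete spectrum. Let $U$ be the sum of its eigenspaces with positive eigenvalue, and put
\[
 E:=U\cap\ker\Div_f,\qquad \omega(X):=\Tr(\LL|_E)-\frac d2,\qquad S_s:=e^{s\LL}.
\]
For $e\in E$, the notation $|e|$ means the weighted $L^2$ norm. Set
\[
 \|h\|_j:=\sup_Xe^{-r}\sum_{l=0}^j|\nabla^lh|,
\]
and let $\mathcal C\subset L^2(e^{-f})$ be the Banach space of continuous tensors with $\|h\|_0<\infty$. Fix a cutoff $\chi$ equal to one on $[0,1]$ and zero on $[2,\infty)$, and put $\chi_\epsilon:=\chi(\epsilon f)$. Its derivatives are bounded uniformly for $\epsilon\le1$.

If $h(t)$ solves the Lichnerowicz heat equation along $\bar g(t)$, then by~\eqref{eq:shrinker} the tensor $k(s)=e^s\phi_{-s}^*h(-e^{-s})$ solves $\partial_sk=\LL k$. For initial data $h(-1)\in\mathcal C$, the barrier $e^{Ct+\rho}$ gives a solution bounded by $Ce^r\|h(-1)\|_0$ on each compact subinterval of $[-1,0)$. By uniqueness in $L^2(e^{-f})$, every solution with such a bound satisfies
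\begin{equation}\label{eq:semigroup}
 e^s\phi_{-s}^*h(-e^{-s})=S_s\,h(-1).
\end{equation}
Property (P1) gives $r\circ\phi_{-s}\le e^{-s/2}r+C$. Interior estimates therefore imply, for $h\in\mathcal C$ and $s>0$,
\begin{equation}\label{eq:smoothing}
 |\nabla^jS_sh|\le C_{j,s}\exp(e^{-s/2}r)\,\|h\|_0.
\end{equation}

\begin{lemma}\label{lem:linear}
The following statements hold.
\begin{enumerate}
\item Every element of $U$ and each of its derivatives is $O(e^{r/2})$. For every $\theta>0$, every $h\in\mathcal C\cap U^\perp$ and every integer $s\ge1$,
\[
 \|S_sh\|_3\le C_\theta e^{\theta s}\|h\|_0.
\]
\item Every element of $U\cap E^\perp$ is a $\|\cdot\|_3$-limit of Lie derivatives $L_V\bar g$ with $V$ compactly supported. If $V$ is a Killing field, then $\|L_{\chi_\epsilon V}\bar g\|_3\to0$ as $\epsilon\to0$.
\item Each $\vartheta_a^*$ preserves $E$ and has determinant one on it.
\item One has $\Ric\in E$ and $\omega(X)\ge1$, with equality if and only if $X$ is linearly stable.
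\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:smoothing}, $S_1$ is compact on $\mathcal C$. The closed invariant subspace $\mathcal C':=\mathcal C\cap U^\perp$ consists of $L^2$ tensors, so the eigenvalues of $S_1$ on it lie in $(0,1]$. Its spectral radius there is at most one. Together with~\eqref{eq:smoothing}, this proves the estimate in (i).

Since $\mathcal C$ is dense in $L^2(e^{-f})$, orthogonal projection identifies $\mathcal C/\mathcal C'$ with $U$. The eigenvalues of $S_1$ on this quotient exceed one. Hence $\mathcal C'$ has an invariant complement of dimension $\dim U$, spanned by generalized eigenvectors with eigenvalues greater than one. This complement must be $U$. Thus $U\subset\mathcal C$, and $U=S_2U$ gives the growth bounds in (i).

On a shrinker, $\LL(L_V\bar g)=L_{V'}\bar g$ with $V'=\Delta V-\nabla_{\nabla f}V+V/2$; see~\cite{CM25}. This identity and its adjoint show that $\Div_f^*\Div_f$ commutes with $\LL$. By (i) it maps $U$ into $U$. It is symmetric there, with kernel $E$. Therefore every element of $U\cap E^\perp$ has the form $L_V\bar g$ with $V\in\Div_fU$. Such a field and its derivatives are $O((1+r)e^{r/2})$, so $L_{\chi_\epsilon V}\bar g\to L_V\bar g$ in $\|\cdot\|_3$.

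If $V$ is Killing, then $\nabla^2(Vf)=0$, so $[V,\nabla f]$ is parallel. Hence $|\nabla_{\nabla f}V|\le C(1+|V|)$. Outside a compact set, $f$ grows exponentially along $\phi_s$. Thus $V$ has polynomial growth, and so do its derivatives, by the equation $\nabla^2V=\Rm*V$. This proves (ii).

On components with a Euclidean index, $\LL$ is the drift Laplacian and is nonpositive. By separation of variables, $E$ is therefore spanned by the tensors $H(y)k$. Here $H$ is a Hermite polynomial of some degree $j$, and $k$ is a $\Div_{f_0}$-free eigentensor on $X_0$ with eigenvalue $\mu>j/2$. The eigenvalue of $Hk$ is $\mu-j/2$. Translation changes $H$ by polynomials of lower degree, which proves (iii).

Finally, $\Div_f\Ric=0$ and $\LL\Ric=\Ric$. Also $\Ric\ne0$, since a Ricci-flat shrinker is flat. Thus $\Ric$ and the tensors $y_j\Ric$ contribute $1+d/2$ to $\Tr(\LL|_E)$. They span $E$ exactly when $X$ is linearly stable.
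\end{proof}

\subsection{Coordinates from distance measurements}
A \emph{frame} at $x$ is a linear isomorphism $F$ from $\R^n$ to the tangent space at $x$. It need not be orthonormal. For a metric $g$, a vector $v\in\R^n$ and a small matrix $b$, let $F\star_g(v,b)$ be the parallel transport of $F\circ(\Id+b)$ along $t\mapsto\exp^g(tFv)$, $0\le t\le1$.

Fix an orthonormal frame $\bar F$ at $o$ whose last $d$ vectors are the $\partial_{y_j}$, and regard $\R^d$ as the corresponding subspace of $\R^n$. Fix also a metric on the frame bundle $\mathcal FX$. The operation $\star_{\bar g}$ identifies $T_{\bar F}\mathcal FX$ with the space of pairs $(v,b)$. A vector field $V$ lifts to $\mathcal FX$, and we write $V^{(1)}$ for the value of its lift at $\bar F$. Let $\mathfrak k$ be the space of these values for Killing fields, and choose a complement:
\[
 T_{\bar F}\mathcal FX=Z\oplus\mathfrak k.
\]

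\begin{lemma}\label{lem:coordinates}
There are diffeomorphism-invariant functions $\xi(g,F)\in E$ and $\zeta(g,F)\in Z$ with the following properties.
\begin{enumerate}
\item For some compact $\Omega\subset X$, they are defined and $C^1$ near $(\bar g,\bar F)$ in $C^2(\Omega)\times\mathcal FX$. They vanish at $(\bar g,\bar F)$.
\item At that point, $\mathrm D(\xi,\zeta)[e,z+k]=(e,z)$ for $e\in E$, $z\in Z$ and $k\in\mathfrak k$.
\item Every frame $F$ near $\bar F$ with $\zeta(\bar g,F)=0$ is the image of $\bar F$ under an isometry.
\end{enumerate}
\end{lemma}
\begin{proof}
For $v,w\in\R^n$ put
\[
 O_{v,w}(g,F):=d_g\bigl(\exp^g(Fv),\exp^g(Fw)\bigr).
\]
Consider the pairs with $0<O_{v,w}(\bar g,\bar F)<1/(2K)$. Each such function is $C^1$ in the sense of (i), by the dependence of geodesics on their data. We claim that the common kernel of their differentials on $E\oplus T_{\bar F}\mathcal FX$ is $\mathfrak k$. It clearly contains $\mathfrak k$.

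Let $(e,\dot F)$ lie in the common kernel. Put $\gamma(v):=\exp^{\bar g}(\bar Fv)$, and let $Y(v)\in T_{\gamma(v)}X$ be the variation of $\exp^g(Fv)$ in the direction $(e,\dot F)$. If $c:[0,l]\to X$ is the unit-speed minimizing geodesic from $\gamma(v)$ to $\gamma(w)$, with $0<l<1/(2K)$, then
\begin{equation}\label{eq:firstvariation}
 \frac12\int_0^le(c',c')\,dt+\langle Y(w),c'(l)\rangle-\langle Y(v),c'(0)\rangle=0.
\end{equation}
Since $\gamma$ is onto, $c'(0)$ can be any unit vector. Hence $Y(v)$ depends only on $\gamma(v)$, and $Y$ is a vector field on $X$. It is smooth, because near any point \eqref{eq:firstvariation}, for $n$ suitable fixed choices of $w$, gives its components in a smooth frame. Differentiating~\eqref{eq:firstvariation} in $l$ gives $e+L_Y\bar g=0$.

Along geodesics from $o$, the field $Y$ solves the Jacobi equation with a source bounded by $C|\nabla e|$. Thus $|Y|\le Ce^{Cr}$, and we may integrate by parts:
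\[
 \int\langle e,e\rangle\,e^{-f}=-\int\langle e,L_Y\bar g\rangle\,e^{-f}=2\int\langle\Div_fe,Y\rangle\,e^{-f}=0.
\]
Therefore $e=0$ and $Y$ is Killing. The variations $\dot F$ and $Y^{(1)}$ induce the same variation of $\exp\circ F$, so they are equal. This proves the claim.

The space $E\oplus T_{\bar F}\mathcal FX$ is finite-dimensional, so finitely many of the differentials already have common kernel $\mathfrak k$. Subtract from these functions their values at $(\bar g,\bar F)$, and compose with a linear left inverse of their joint differential on $E\oplus Z$. This gives (i) and (ii). By (ii), the zero set of $\zeta(\bar g,\cdot)$ is a submanifold of dimension $\dim\mathfrak k$ near $\bar F$. It contains a piece of the orbit of $\bar F$, which has the same dimension. This proves (iii).
\end{proof}

By the implicit function theorem, for $(g,F)$ near $(\bar g,\bar F)$ there is a unique $z$ in a fixed small ball of $Z$ with $\zeta(g,F\star_gz)=0$. Define the \emph{normalization} by
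\[
 \mathsf N(g,F):=F\star_gz.
\]
It is $C^1$, commutes with diffeomorphisms, and satisfies $\mathsf N(\bar g,\bar F)=\bar F$.

\section{Comparison over one rescaling step}\label{sec:step}

\subsection{Charts and successor frames}

\begin{definition}\label{def:charts}
Let $g$ be a complete metric on an $n$-manifold.
\begin{enumerate}
\item (Chart) An \emph{$\epsilon$-chart} is an embedding $\iota$ of $B(o,1/\epsilon)\subset X$ with $\|\iota^*g-\bar g\|_{C^{\lfloor1/\epsilon\rfloor}}\le\epsilon$.
\item (Standard frame) A frame $F$ is \emph{$\epsilon$-standard} if $\dist(\iota^*F,\bar F)\le\epsilon$ for some $\epsilon$-chart $\iota$. We call such a chart \emph{adapted} to $F$.
\item (Central point) A point is \emph{$\epsilon$-central} if it lies in $\iota(B(o,D+\epsilon))$ for some $\epsilon$-chart $\iota$.
\end{enumerate}
\end{definition}

For small $\epsilon$, the maps $\xi$, $\zeta$ and $\mathsf N$ are defined on $\epsilon$-standard frames, independently of the chart, and $|\xi|\le C\epsilon$ there.

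Choose $D_1\ge D+2$ such that
\begin{equation}\label{eq:D1}
 \Bigl\{f_0\le\sup_{B(o,D+1)}f,\ |y|\le d\Bigr\}\subset B(o,D_1-1).
\end{equation}
Fix an integer step length $s\ge3$, and put
\begin{equation}\label{eq:lattice}
 \Gamma:=\{a\in e^{-s/2}\mathbb Z^d:|a|\le D_1+d\},\qquad\text{so that}\quad\#\Gamma\le Ce^{ds/2}.
\end{equation}
For a flow $g(t)$, write $g_+:=e^sg(-e^{-s})$. For $a\in\Gamma$, the map $\Phi_a:=\vartheta_a\circ\phi_{-s}$ satisfies $\Phi_a^*\bar g_+=\bar g$. Define a matrix $b_s$ by $d\phi_{-s}\circ\bar F=\bar F\circ b_s$. The \emph{successor} of a frame $F$ in the direction $a$ is
\begin{equation}\label{eq:successor}
 F_a:=\mathsf N\Bigl(g_+,\ \bigl(F\star_{g(-1)}(a,0)\bigr)\circ b_s\Bigr).
\end{equation}
On the model, $\bar F_a=d\Phi_a\circ\bar F$. If $g_i(t)$ are controlled and $\iota_i$ are $\epsilon_i$-charts for $g_i(-1)$ adapted to $F_i$, with $\epsilon_i\to0$, then (P2) gives
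\begin{equation}\label{eq:successor-limit}
 (\iota_i\circ\Phi_a)^*(g_{i,+},F_{i,a})\longrightarrow(\bar g,\bar F).
\end{equation}
In particular, $F_a$ is defined whenever $F$ is $\epsilon$-standard with $\epsilon$ small in terms of $s$.

The next lemma follows a singular point with no loss of accuracy. The number of choices is $\#\Gamma$, however small $\epsilon$ is.

\begin{lemma}\label{lem:follow}
For every $s$ and every sufficiently small $\epsilon>0$, there is $\epsilon'\in(0,\epsilon]$ with the following property. Let $g(t)$ be controlled and let $F$ be $\epsilon$-standard for $g(-1)$. Suppose that $x$ is within $g(-1)$-distance $D_1$ of the base point of $F$, and is $\epsilon'$-central for $g_+$. Then there is $a\in\Gamma$ such that $F_a$ is $\epsilon$-standard for $g_+$, and $x$ is within $g_+$-distance $D_1$ of its base point.
\end{lemma}
\begin{proof}
We first choose $\epsilon_1>0$ such that every $2\epsilon_1$-standard frame of $(X,\bar g)$ that is based in $B(o,D+D_1+2)$ and has $\zeta=0$ lies in the orbit of $\bar F$. If there were no such number, the adapted charts of a sequence of counterexamples would subconverge to an isometry of $X$. After applying its inverse, the frames would converge to $\bar F$, contrary to Lemma~\ref{lem:coordinates}(iii).

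Next we show that, for small $\epsilon$ and any $\epsilon'\le\epsilon$, the conclusion holds with $\epsilon_1$ in place of $\epsilon$. Consider a sequence with $\epsilon_i\to0$. In the adapted charts, the points $x_i$ subconverge to a point $x_\infty$ whose Euclidean coordinate has norm at most $D_1$. Let $a\in\Gamma$ be a nearest lattice point. The Euclidean coordinate of $\Phi_a^{-1}(x_\infty)$ then has norm at most $d$. Since the $x_i$ are $\epsilon_i$-central for $g_{i,+}$, some isometry of $X$ maps $\Phi_a^{-1}(x_\infty)$ into $B(o,D+1)$. Isometries preserve $f_0$, so~\eqref{eq:D1} puts $\Phi_a^{-1}(x_\infty)$ in $B(o,D_1-1)$. Now~\eqref{eq:successor-limit} proves the assertion for large $i$.

Finally, fix such an $\epsilon$ and consider a sequence with $\epsilon_i'\to0$. In the charts that make $x_i$ central for $g_{i,+}$, the frames just found subconverge to a frame of $X$. It is $2\epsilon_1$-standard and based in $B(o,D+D_1+2)$, and it has $\zeta=0$. Hence it is the image of $\bar F$ under an isometry. Composing the charts with this isometry shows that the frames are $\epsilon$-standard for large $i$.
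\end{proof}

\subsection{A local gauge between two flows}
For a metric $g$ on $M$, a point $x$ and $0<\delta<1$, put
\[
 R(\delta):=\frac12\log\frac1\delta,\qquad
 \|h\|_{g,x,R}:=\sup_{B_g(x,R)}e^{-d_g(x,\cdot)}\sum_{j=0}^3|\nabla^jh|_g.
\]

\begin{lemma}\label{lem:gauge}
Let $g_i(t)$ and $g_i'(t)$ be controlled. Let $\delta_i\to0$, and write $R_i:=R(\delta_i)$ and $B_i(R):=B_{g_i(-1)}(x_i,R)$. Suppose that $\psi_i:B_i(R_i)\to M$ are embeddings with
\[
 \|\psi_i^*g_i'(-1)-g_i(-1)\|_{g_i(-1),x_i,R_i}\le C\delta_i.
\]
For large $i$ there are diffeomorphisms $u_{i,t}$ of $M$, $-1\le t\le-e^{-s}$, with $u_{i,-1}=\Id$, such that the tensors
\[
 h_i(t):=(\psi_i\circ u_{i,t}^{-1})^*g_i'(t)-g_i(t)
\]
have the following properties on $B_i(R_i/2)$.
\begin{enumerate}
\item The metrics $g_i+h_i$ solve the Ricci--DeTurck equation with background $g_i(t)$.
\item Near each point $z$, the parabolic $C^{2,1/2}$ norm of $h_i$ is at most $C_s\delta_i\exp d_{g_i(-1)}(x_i,z)$. Each spatial derivative at time $-e^{-s}$ satisfies a bound of the same form.
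\item On each ball $B_i(R)$ of fixed radius, $u_{i,t}$ is $O(\delta_i)$-close to the identity in $C^1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The initial difference is $O(\delta_i^{1/2})$ in $C^3(B_i(R_i))$. We claim that $\psi_i^*g_i'(t)-g_i(t)\to0$ in $C^2(B_i(7R_i/8))$, uniformly for $-1\le t\le-e^{-s}$. Otherwise, take smooth limits of the two flows, based at points where this fails and at their images. The maps $\psi_i$ are bounded in $C^4$, so they subconverge in $C^3_{\mathrm{loc}}$ to a local isometry between the complete limits at time $-1$. By~\cite{ChenZhu} it remains a local isometry at later times, a contradiction.

Choose cutoffs $\beta_i$ with bounded derivatives, equal to one on $B_i(5R_i/6)$ and supported in $B_i(7R_i/8)$. Put
\[
 \hat g_i(t):=g_i(t)+\beta_i\bigl(\psi_i^*g_i'(t)-g_i(t)\bigr).
\]
Let $u_{i,t}$ be the harmonic map heat flow from $(M,\hat g_i(t))$ to $(M,g_i(t))$ starting at the identity. The identity solves this problem when $\hat g_i=g_i$. The difference $\hat g_i-g_i$ tends to zero in $C^2$, and its time derivative is bounded in $C^2$. Since the geometry is uniformly bounded, Schauder estimates and the implicit function theorem give a solution on the whole interval, tending to the identity in the parabolic $C^{2,1/2}$ norm. These maps are diffeomorphisms.

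On $B_i(3R_i/4)$, DeTurck's calculation now gives (i), and $h_i\to0$ in $C^{1,1/2}$. The equation has the form
\[
 \partial_th=(g+h)^{jk}\nabla_j\nabla_kh+\Rm*h+\nabla h*\nabla h,
\]
with coefficients depending smoothly on $h$. Since $h$ is small,
\[
 \bigl(\partial_t-(g+h)^{jk}\nabla_j\nabla_k\bigr)|h|^2\le C_s|h|^2.
\]
With $\rho$ from (P3), the maximum principle gives
\[
 |h_i|^2\le C_se^{C_s(t+1)}\Bigl(\delta_i^2e^{2\rho}+e^{20(\rho+1-3R_i/4)}\Bigr).
\]
On $B_i(R_i/2+2)$ the second term in parentheses is at most $Ce^{-5R_i}=C\delta_i^{5/2}$. This gives the zeroth-order bound in (ii). Regard the equation as a linear system with bounded H\"older coefficients. The Schauder estimates, up to the initial time and in the interior, give the rest of (ii). Finally, $u_{i,t}$ is the flow of the DeTurck vector field, which is a contraction of $\nabla h_i$. Thus (ii) implies (iii).
\end{proof}

\subsection{Invariance of the unstable cone}
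Fix $\lambda>0$ no larger than the smallest eigenvalue of $\LL|_E$. Constants may now also depend on $\lambda$. For $a\in\Gamma$ put $\Lambda_a:=S_s\vartheta_a^*|_E$. The bound for $|a|$ is independent of $s$. By Lemma~\ref{lem:linear}(iii),
\begin{equation}\label{eq:Lambda}
 |\Lambda_ae|\ge C^{-1}e^{\lambda s}|e|,\qquad \det\Lambda_a=e^{s\Tr(\LL|_E)}.
\end{equation}

\begin{definition}\label{def:aligned}
Fix $\eta\in(0,1]$. Let $F$ be an $\epsilon$-standard frame for $g$, based at $x$, with adapted chart $\iota$. For $e\in E$ put $\hat e:=\iota_*(\chi_\epsilon e)$, extended by zero. Let $0<\delta<1$ and $|e|\le\delta$. We say that $(g',F')$ is \emph{$(e,\delta)$-aligned} with $(g,F,\iota)$ if there is an embedding $\psi:B_g(x,R(\delta))\to M$ with
\begin{equation}\label{eq:aligned}
 \|\psi^*g'-g-\hat e\|_{g,x,R(\delta)}\le\eta\delta,\qquad
 \dist(\iota^*\psi^*F',\iota^*F)\le\delta.
\end{equation}
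\end{definition}

There is no lower bound on $\delta$, so the comparison ball may be much larger than the chart.

\begin{proposition}[Cone invariance]\label{prop:cone}
For every sufficiently large $s$ there is $C_s$ such that the following holds for each $\eta\in(0,1]$ and all sufficiently small $\epsilon$, depending on $s$ and $\eta$.

Let $g(t),g'(t)$ be controlled, and let $F,F'$ be $\epsilon$-standard at time $-1$. Suppose that $(g'(-1),F')$ is $(e,\delta)$-aligned with $(g(-1),F,\iota)$, where $\delta\le\sqrt\epsilon$. Let $a\in\Gamma$, let $\iota_+$ be an $\epsilon$-chart for $g_+$ adapted to $F_a$, and put
\[
 e_+:=\xi(g_+',F_a')-\xi(g_+,F_a).
\]
Then
\begin{equation}\label{eq:cone}
 |e_+-\Lambda_ae|\le C_s\eta\delta.
\end{equation}
Moreover, $(g_+',F_a')$ is $(e_+,\delta_+)$-aligned with $(g_+,F_a,\iota_+)$ whenever $\max\{|e_+|,e^{\lambda s/2}\delta\}\le\delta_+<1$.
\end{proposition}
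\begin{proof}
Let $x$ and $x_+$ be the base points of $F$ and $F_a$. For the last assertion it suffices to find an embedding $\psi_+$ with
\begin{equation}\label{eq:goal}
 \|\psi_+^*g_+'-g_+-\hat e_+\|_{g_+,x_+,R(\delta)}\le e^{\lambda s/2}\eta\delta,\qquad
 \dist(\iota_+^*\psi_+^*F_a',\iota_+^*F_a)\le e^{\lambda s/2}\delta.
\end{equation}
Fix $s$ and $\eta$, and consider any sequence of data with $\epsilon\to0$. We suppress its index, and prove~\eqref{eq:cone} and~\eqref{eq:goal} along a subsequence. We may assume that $a$ is constant and that $e/\delta\to\bar e$. By~\eqref{eq:successor-limit}, the maps $(\iota\circ\Phi_a)^{-1}\circ\iota_+$ subconverge to an isometry fixing $\bar F$, which is the identity. Limits at the new scale may therefore be computed in either chart.

\emph{Propagation.} Apply Lemma~\ref{lem:gauge}, and provisionally put $\psi_+:=\psi\circ u_{-e^{-s}}^{-1}$ and $h_+:=\psi_+^*g_+'-g_+$. Since $e^{s/2}\ge4$, property (P1) gives
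\[
 d_{g(-1)}(x,\cdot)\le\tfrac14d_{g_+}(x_+,\cdot)+C.
\]
Thus $h_+$ is eventually defined on $B_{g_+}(x_+,R(\delta)+1)$, and there
\begin{equation}\label{eq:tail}
 |\nabla^jh_+|\le C_{j,s}\,\delta\exp\bigl(\tfrac14d_{g_+}(x_+,\cdot)\bigr).
\end{equation}
The tensors $\delta^{-1}\iota^*h(t)$ subconverge to a solution of the Lichnerowicz heat equation along $\bar g(t)$, bounded by $C_se^r$. Its initial value is $\bar e+k_0$, where $\|k_0\|_0\le\eta$ by~\eqref{eq:aligned}. By~\eqref{eq:semigroup},
\[
 \delta^{-1}\iota_+^*h_+\longrightarrow\bar h:=S_s\vartheta_a^*(\bar e+k_0)\quad\text{in }C^\infty_{\mathrm{loc}}.
\]
Decompose $\vartheta_a^*k_0$ along $E$, $U\cap E^\perp$ and $U^\perp$. Lemma~\ref{lem:linear}(i)--(ii) gives a compactly supported field $V$ and $e'\in E$ with
\begin{equation}\label{eq:decomposition}
 \bar h=e'+L_V\bar g+k_1,\qquad |e'-\Lambda_a\bar e|\le C_s\eta,\qquad \|k_1\|_3\le Ce^{\lambda s/4}\eta.
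\end{equation}
Here and below, $C$ is independent of $s$ and $\eta$, and $C_s$ is independent of $\eta$.

\emph{Change of gauge.} Parallel transport and $\mathsf N$ are $C^1$ and commute with diffeomorphisms. Hence \eqref{eq:successor}, \eqref{eq:aligned} and Lemma~\ref{lem:gauge} show that $\psi_+^*F_a'$ and $F_a$ differ by $O(\delta)$. In the chart $\iota_+$, their difference divided by $\delta$ subconverges to some $\dot F\in T_{\bar F}\mathcal FX$.

Let $W$ be a fixed compactly supported field on $X$. Precomposing $\psi_+$ with the time-$\delta$ flow of $(\iota_+)_*W$ replaces $(\bar h,\dot F)$ by
\[
 (\bar h+L_W\bar g,\ \dot F-W^{(1)}).
\]
It does not affect~\eqref{eq:tail} outside a fixed ball. Choose a Killing field $Y$ such that $z:=\dot F+V^{(1)}-Y^{(1)}$ belongs to $Z$. Take $W:=-V+\chi_\nu Y$, with $\nu$ so small that $\chi_\nu=1$ near $o$ and $\|L_{\chi_\nu Y}\bar g\|_3\le\eta$. After this change of $\psi_+$,
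\[
 (\bar h,\dot F)=(e'+k_2,z),\qquad \|k_2\|_3\le Ce^{\lambda s/4}\eta.
\]

\emph{Normalization.} The function $\zeta$ vanishes at both $(g_+,F_a)$ and $(g_+',F_a')$. Since $\xi$ and $\zeta$ are invariant and $C^1$, Lemma~\ref{lem:coordinates}(ii) gives
\[
 \Bigl(\lim\frac{e_+}\delta,\ 0\Bigr)=\mathrm D(\xi,\zeta)[e'+k_2,z]=(e',z)+\mathrm D(\xi,\zeta)[k_2,0].
\]
These functions do not depend on $s$. Writing $\bar e_+:=\lim e_+/\delta$, we obtain
\[
 |\bar e_+-e'|+|z|+\|\bar h-\bar e_+\|_3\le Ce^{\lambda s/4}\eta\le\tfrac12e^{\lambda s/2}\eta
\]
when $s$ is large. With~\eqref{eq:decomposition}, this proves~\eqref{eq:cone}, after enlarging $C_s$. It also proves the second inequality in~\eqref{eq:goal}, and the first one on every ball of fixed radius.

By~\eqref{eq:tail} and Lemma~\ref{lem:linear}(i), the weighted norms of $h_+$ and $\hat e_+$ outside a sufficiently large fixed ball have sum at most $\eta\delta$. This completes the proof of~\eqref{eq:goal}.
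\end{proof}

\section{The volume estimate and genericity}\label{sec:volume}

\subsection{Trapped flows}
Let $\mathcal T_K$ be the set of metrics with $1/K\le T\le K$ whose flows satisfy
\[
 |\Rm|\le\frac K{T-t},\qquad \inj g(t)\ge\frac{\sqrt{T-t}}K\qquad(0\le t<T).
\]
By Perelman's noncollapsing theorem~\cite[Section~4]{Per}, the initial metric of every Type~I flow belongs to $\mathcal T_K$ for some integer $K$. The set $\mathcal T_K$ is closed, and $T$ is continuous on it. Indeed, let $g_i\to g$ with $g_i\in\mathcal T_K$ and $T(g_i)\to T_\infty$. Continuous dependence gives $T(g)\le T_\infty$, and the bounds pass to the limit with $T_\infty$ in place of $T$. Since the curvature is unbounded at $T(g)$, equality holds.

Fix models $X_1,\dots,X_\ell$, where $\ell\in\{1,2\}$. For $\sigma>0$ and $0<\tau_0\le1/(4K)$, consider the tuples $(g,x_1,\dots,x_\ell)\in\mathcal T_K\times M^\ell$ such that:
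\begin{enumerate}
\item for every $0<\tau\le2\tau_0$ and every $\alpha$, the point $x_\alpha$ is $\sigma$-central for $\tau^{-1}g(T-\tau)$ with respect to $X_\alpha$;
\item if $\ell=2$, the two points have distance at least $1/\sigma$ in $\tau_0^{-1}g(T-\tau_0)$.
\end{enumerate}
Let $\mathcal B(\sigma,\tau_0)$ be the closure of this set. Its elements satisfy (ii). They also satisfy (i) with $2\sigma$ in place of $\sigma$, since at each fixed $\tau$ we may use the chart of a sufficiently close approximating tuple.

\begin{proposition}\label{prop:volume}
Suppose that
\begin{equation}\label{eq:excess}
 \sum_{\alpha=1}^\ell\omega(X_\alpha)>1.
\end{equation}
There is $\sigma>0$, depending only on $K$ and the models, such that for every $\tau_0$ the projection of $\mathcal B(\sigma,\tau_0)$ to $\Met(M)$ is negligible.
\end{proposition}

The proof occupies the next three subsections.

\subsection{Choice of parameters}\label{subsec:parameters}
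We now write $E:=\bigoplus_\alpha E_\alpha$ and $\Gamma:=\prod_\alpha\Gamma_\alpha$. For $a\in\Gamma$, let $\Lambda_a$ be the direct sum of the maps in~\eqref{eq:Lambda}. Use one value of $\lambda$ for all the models. Put $m:=\dim E$; then $m\ge2$ by~\eqref{eq:excess}. Fix a basis $e^0,\dots,e^{m-1}$ of $E$ with
\[
 e^0:=(-2\Ric_{X_\alpha})_\alpha.
\]
The remaining parameters are chosen in the following order.
\begin{enumerate}[label=\textup{\arabic*.}]
\item \emph{Step length.} By \eqref{eq:lattice}, \eqref{eq:Lambda} and \eqref{eq:excess}, we can take $s$ so large that Proposition~\ref{prop:cone} applies to each model and
\begin{equation}\label{eq:choice}
 |\Lambda_ae|\ge2e^{\lambda s/2}|e|,\qquad 2^m\,\#\Gamma\,e^{-s\Tr(\LL|_E)}\le\tfrac12e^{-s}.
\end{equation}
\item \emph{Aperture.} Choose $\eta\in(0,1]$ with $2C_s\eta\le1$, where $C_s$ is the largest of the constants in~\eqref{eq:cone}.
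\item \emph{Accuracy of frames.} Choose $\epsilon$ so small that Lemma~\ref{lem:follow} and Proposition~\ref{prop:cone} apply, and that $|\xi|\le\sqrt\epsilon/4$ on $\epsilon$-standard frames. Lemma~\ref{lem:family} below imposes one more upper bound, depending only on $\eta$ and the fixed data. Let $\epsilon'$ be given by Lemma~\ref{lem:follow} for all the models.
\item \emph{Accuracy of trapping.} Choose $\sigma$ small in terms of $\epsilon$ and $\eta$, as required in Lemma~\ref{lem:family}. Require also that a $2\sigma$-central point remains $\epsilon'$-central when the metric is multiplied by a factor in $[1,1+\sigma]$.
\end{enumerate}

\subsection{A transverse family of initial metrics}
Fix $(g_*,x_1^*,\dots,x_\ell^*)\in\mathcal B(\sigma,\tau_0)$ and put $T_*:=T(g_*)$. Given tensors $k_1,\dots,k_{m-1}$ on $M$, a metric $g$ near $g_*$, and a small parameter $q=(q_0,p)\in\R\times\R^{m-1}$, define
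\[
 g_p:=g+\sum_{l=1}^{m-1}p_lk_l,\qquad T_q:=T_*+\tau_0q_0,\qquad G(q):=\tau_0^{-1}g_p(T_q-\tau_0).
\]
Put also $\xi_0(q):=q_0e^0+\sum_lp_le^l$.

\begin{lemma}\label{lem:family}
There are linearly independent tensors $k_l$, a cube $Q$ centered at zero, a neighborhood $\mathcal O$ of $g_*$, and frames $F_\alpha(q)$ with the following properties for all $g\in\mathcal O$ and $q\in Q$.
\begin{enumerate}
\item The frame $F_\alpha(q)$ is $\epsilon$-standard for $G(q)$, with an adapted chart $\iota_\alpha(q)$. Its base point is within distance $D+1$ of $x_\alpha^*$.
\item If $q'\in Q\setminus\{q\}$ and $e=(e_\alpha)_\alpha:=\xi_0(q')-\xi_0(q)$, then $|e|\le\sqrt\epsilon$, and $(G(q'),F_\alpha(q'))$ is $(e_\alpha,|e|)$-aligned with $(G(q),F_\alpha(q),\iota_\alpha(q))$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $t_0:=T_*-\tau_0$ and $G_*:=\tau_0^{-1}g_*(t_0)$. Let $\iota_\alpha$ be $2\sigma$-charts for $G_*$ that make the points $x_\alpha^*$ central. We use their restrictions as $\epsilon$-charts.

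By DeTurck's construction, the derivative of $g\mapsto g(t_0)$ at $g_*$ in a direction $k$ is the solution of the Lichnerowicz heat equation with initial value $k$, plus a Lie derivative of $g_*(t_0)$. The values of these solutions at $t_0$ are dense in $C^3(M)$. Indeed, a distribution annihilating all of them is the terminal value of a solution of the adjoint equation that is smooth for $t<t_0$ and vanishes at $t=0$. It is zero by backward uniqueness for linear parabolic equations~\cite{LM}.

We can therefore choose smooth tensors $k_l$ and vector fields $V_l$ as follows. Let $\Theta_p$ be the time-one flow of $\sum_lp_lV_l$, and put $\tilde G(q):=\Theta_p^*G(q)$. At $(g,q)=(g_*,0)$,
\[
 \Bigl\|\partial_{p_l}\tilde G-\sum_\alpha\hat e^{\,l}_\alpha\Bigr\|_{C^3(M,G_*)}<\sigma,
 \qquad \partial_{q_0}\tilde G=-2\Ric(G_*).
\]
A small perturbation makes the $k_l$ linearly independent.

Fix $\alpha$, and use the norm $\|\cdot\|_{G_*,\iota_\alpha(o),\infty}$. The tensor $\partial_{q_0}\tilde G-\hat e^{\,0}_\alpha$ and its first three derivatives are $O(\sigma)$ where $\chi_\epsilon=1$. Elsewhere they are bounded, by the Type~I condition. Its norm is therefore at most $C\sigma+C\exp(-\epsilon^{-1/2})$. For $l\ge1$, the support of the tensor belonging to the other point, if there is one, lies at distance at least $1/\sigma-C_\epsilon$. Hence $\partial_{p_l}\tilde G-\hat e^{\,l}_\alpha$ has norm at most $C\sigma+C_\epsilon e^{-1/\sigma}$. Choosing first $\epsilon$ and then $\sigma$ small, we obtain
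\[
 \|\mathrm D\tilde G[q]-\hat e_\alpha\|_{G_*,\iota_\alpha(o),\infty}\le\frac\eta4|e|,\qquad e=\xi_0(q).
\]
These choices are independent of $g_*$ and $\tau_0$.

By continuity, the same inequality holds with $\eta/2$ for the derivative at every point of a small cube $Q$, and for every $g$ near $g_*$. Define
\[
 \iota_\alpha(q):=\Theta_p\circ\iota_\alpha,\qquad F_\alpha(q):=d\iota_\alpha(q)\circ\bar F,\qquad \psi:=\Theta_{p'}\circ\Theta_p^{-1}.
\]
Then $\psi^*F_\alpha(q')=F_\alpha(q)$ and $\Theta_p^*(\psi^*G(q')-G(q))=\tilde G(q')-\tilde G(q)$. Integrate along the segment from $q$ to $q'$. After shrinking $Q$ and $\mathcal O$, this gives (ii). Assertion (i) follows by continuity.
\end{proof}

\subsection{Proof of the volume estimate}
\begin{proof}[Proof of Proposition~\ref{prop:volume}]
Keep the notation of Lemma~\ref{lem:family}, and write $Q=[-c,c]^m$. Shrink $Q$ and then $\mathcal O$, taking $\mathcal O$ closed, and choose a compact neighborhood $W$ of $(x_\alpha^*)_\alpha$ in $M^\ell$. We can arrange that $|T-T_*|\le c\tau_0/2$ on $\mathcal O\cap\mathcal T_K$. We can also arrange that, for every tuple in $W$, the point $x_\alpha$ is within $G(q)$-distance $D_1$ of the base point of $F_\alpha(q)$. The set
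\[
 \mathcal P:=\{g\in\mathcal O:(g,x)\in\mathcal B(\sigma,\tau_0)\text{ for some }x\in W\}
\]
is closed. Since $\Met(M)\times M^\ell$ is second countable, countably many such sets cover the projection of $\mathcal B(\sigma,\tau_0)$. It therefore suffices to show that, for each $g\in\mathcal P$, the compact set
\[
 P:=\{p\in[-c,c]^{m-1}:g_p\in\mathcal P\}
\]
has measure zero. We write $|\cdot|$ for the outer Lebesgue measure of a set. For every $p\in P$, choose a corresponding tuple $(x_\alpha(p))_\alpha\in W$.

Put $\tau_j:=e^{-js}\tau_0$. For a large integer $J$, the set
\[
 A_J:=\{(q_0,p):p\in P,\ T(g_p)-\sigma\tau_J\le T_q\le T(g_p)\}
\]
lies in $Q$, and
\begin{equation}\label{eq:lower}
 |A_J|=\sigma e^{-Js}|P|.
\end{equation}
For $q\in A_J$ and $0\le j\le J$, define
\[
 g_{q,j}(t):=\tau_j^{-1}g_p(T_q+\tau_jt),\qquad -2\le t<0.
\]
These flows are controlled because $T_q\le T(g_p)$. They satisfy $g_{q,0}(-1)=G(q)$ and $(g_{q,j})_+=g_{q,j+1}(-1)$. Moreover, $T_q-\tau_j=T(g_p)-\tau$ for some $\tau\in[\tau_j,(1+\sigma)\tau_j]$. By the choice of $\sigma$, each $x_\alpha(p)$ is $\epsilon'$-central for $g_{q,j}(-1)$.

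Apply Lemma~\ref{lem:follow} repeatedly, starting from $F_{\alpha,0}(q):=F_\alpha(q)$. It assigns to each $q\in A_J$ an itinerary $(a_0,\dots,a_{J-1})\in\Gamma^J$ whose successive frames $F_{\alpha,j}(q)$ are $\epsilon$-standard for $g_{q,j}(-1)$. Fix adapted charts, using $\iota_\alpha(q)$ when $j=0$. For $1\le j\le J$ put
\[
 \xi_j(q):=\bigl(\xi(g_{q,j}(-1),F_{\alpha,j}(q))\bigr)_\alpha\in E.
\]

Let $A\subset A_J$ be the set of parameters with a given itinerary. For distinct $q,q'\in A$, put $w_j:=\xi_j(q')-\xi_j(q)$, so that $|w_j|\le\sqrt\epsilon$. We claim that at each level $j$ and for each $\alpha$, the framed metric of $q'$ is $(w_{j,\alpha},|w_j|)$-aligned with that of $q$. For $j=0$ this is Lemma~\ref{lem:family}(ii). If it holds at level $j<J$, then \eqref{eq:cone} and~\eqref{eq:choice} give
\[
 |w_{j+1}-\Lambda_{a_j}w_j|\le2C_s\eta|w_j|\le|w_j|\le\tfrac12|\Lambda_{a_j}w_j|.
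\]
Consequently,
\begin{equation}\label{eq:expansion}
 |w_{j+1}|\ge\tfrac12|\Lambda_{a_j}w_j|\ge e^{\lambda s/2}|w_j|.
\end{equation}
Proposition~\ref{prop:cone}, with $\delta_+=|w_{j+1}|$, proves the claim at level $j+1$.

By~\eqref{eq:expansion}, the map $\xi_{j+1}(q)\mapsto\Lambda_{a_j}\xi_j(q)$ is well defined and $2$-Lipschitz on $\xi_{j+1}(A)$. Hence
\[
 e^{s\Tr(\LL|_E)}\,|\xi_j(A)|\le2^m|\xi_{j+1}(A)|.
\]
The set $\xi_J(A)$ lies in the unit ball, and $\xi_0$ is a fixed linear isomorphism. Iterating and summing over all itineraries, we obtain from~\eqref{eq:choice}
\[
 |A_J|\le C\bigl(2^m\,\#\Gamma\,e^{-s\Tr(\LL|_E)}\bigr)^J\le C2^{-J}e^{-Js}.
\]
Comparison with~\eqref{eq:lower} gives $\sigma|P|\le C2^{-J}$. Letting $J\to\infty$ proves that $|P|=0$.
\end{proof}

\subsection{Completion of the proofs}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix an integer $K$. By Lemma~\ref{lem:linear}(iv), condition~\eqref{eq:excess} holds for every single unstable model and for every pair of models. Call these the admissible tuples. For each of them, let $\sigma$ be given by Proposition~\ref{prop:volume}. Choose an open neighborhood of the tuple, in the pointed smooth topology, whose members admit $\sigma/4$-charts from the given models that preserve the base points. Models have uniformly bounded geometry, so this topology agrees on them with the pointed Gromov--Hausdorff topology and is second countable. Hence countably many of these neighborhoods cover the admissible tuples.

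Let $\mathcal N$ be the union of the projections of the sets $\mathcal B(\sigma,\tau_0)$, taken over all integers $K$, these countably many tuples, and all rational $\tau_0\in(0,1/(4K)]$. It is negligible by Proposition~\ref{prop:volume}.

Suppose that the Type~I flow of $g$ violates (i) or (ii), and choose $K$ with $g\in\mathcal T_K$. The flow is then modeled on an admissible tuple $(X_\alpha')_\alpha$ at points $x_\alpha$. When there are two points, they define different singular points. By the rescaled form of (P1), their distance is then bounded below as $t\uparrow T$.

By Lemma~\ref{lem:basepoint} and~\eqref{eq:D}, the base point of every limit at $x_\alpha$ lies, after a translation, in $B(o_\alpha',D-1)$. The tuple $(X_\alpha')_\alpha$ lies in the neighborhood of one of the selected tuples $(X_\alpha)_\alpha$. Composing charts shows that, for all sufficiently small $\tau$, the point $x_\alpha$ is $\sigma$-central for $\tau^{-1}g(T-\tau)$ with respect to $X_\alpha$. Thus $(g,x_1,\dots,x_\ell)\in\mathcal B(\sigma,\tau_0)$ for some small rational $\tau_0$, and $g\in\mathcal N$.
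\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
We use the following uniqueness statement. If one tangent flow at a singular point of a closed Ricci flow is smooth and compact~\cite{CMZ}, smooth and asymptotically conical~\cite{LYZ}, or a free finite quotient of a generalized cylinder \cite[Theorem~1.1 and Section~8]{Li}, then every tangent flow at that point is isometric to it.

In the compact case the rescaled flow converges smoothly on all of $M$, up to diffeomorphisms. It is therefore Type~I, and (i) follows from Theorem~\ref{thm:main}(i).

For a Type~I flow, the conjugate heat kernel based at $(x,T)$ satisfies Gaussian bounds centered at $x$~\cite{MM}. Hence the measured tangent flows used in the cited papers are the pointed limits considered here. The flow is thus modeled on a shrinker at every point with a tangent flow as in (ii), and Theorem~\ref{thm:main} applies.
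\end{proof}

\begingroup\small
\begin{thebibliography}{CCMS24}

\bibitem[BL26]{BL} R.~H. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE-ODI principle}, arXiv:2611.29246.

\bibitem[BR75]{BR} R. Bowen and D. Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. 29 (1975).

\bibitem[CHI04]{CHI} H.-D. Cao, R.~S. Hamilton and T. Ilmanen, \emph{Gaussian densities and stability for some Ricci solitons}, arXiv:math/0404165.

\bibitem[CZ24]{CZ} H.-D. Cao and M. Zhu, \emph{Linear stability of compact shrinking Ricci solitons}, Math. Ann. 390 (2024).

\bibitem[CMZ24]{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{On Ricci flows with closed and smooth tangent flows}, Calc. Var. Partial Differential Equations 63 (2024).

\bibitem[CZ06]{ChenZhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).

\bibitem[CZ17]{ChengZhou} X. Cheng and D. Zhou, \emph{Eigenvalues of the drifted Laplacian on complete metric measure spaces}, Commun. Contemp. Math. 19 (2017).

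\bibitem[CCMS24]{CCMS} O. Chodosh, K. Choi, C. Mantoulidis and F. Schulze, \emph{Mean curvature flow with generic initial data}, Invent. Math. 237 (2024).

\bibitem[CM12]{CM12} T.~H. Colding and W.~P. Minicozzi II, \emph{Generic mean curvature flow I; generic singularities}, Ann. of Math. 175 (2012).

\bibitem[CM21]{CM21} T.~H. Colding and W.~P. Minicozzi II, \emph{Wandering singularities}, J. Differential Geom. 119 (2021).

\bibitem[CM25]{CM25} T.~H. Colding and W.~P. Minicozzi II, \emph{Singularities of Ricci flow and diffeomorphisms}, Publ. Math. Inst. Hautes \'Etudes Sci. (2025).

\bibitem[DHS26]{DHS} J.~M. Daniels-Holgate, O. Hershkovits and G. Sz\'ekelyhidi, \emph{Generic mean curvature flow has finitely many singularities}, arXiv:2610.12763.

\bibitem[EMT11]{EMT} J. Enders, R. M\"uller and P.~M. Topping, \emph{On Type-I singularities in Ricci flow}, Comm. Anal. Geom. 19 (2011).

\bibitem[FL25]{FL} H. Fang and Y. Li, \emph{Strong uniqueness of tangent flows at cylindrical singularities in Ricci flow}, preprint (2025).

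\bibitem[HM11]{HM} R. Haslhofer and R. M\"uller, \emph{A compactness theorem for complete Ricci shrinkers}, Geom. Funct. Anal. 21 (2011).

\bibitem[Hen81]{Hen} D. Henry, \emph{Geometric Theory of Semilinear Parabolic Equations}, Lecture Notes in Math. 840, Springer, 1981.

\bibitem[HSY92]{HSY} B.~R. Hunt, T. Sauer and J.~A. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[Kr\"o15]{Kro} K. Kr\"oncke, \emph{Stability and instability of Ricci solitons}, Calc. Var. Partial Differential Equations 53 (2015).

\bibitem[Li26]{Li} Y. Li, \emph{Strong uniqueness of generalized cylindrical tangent flows}, arXiv:2611.41106.

\bibitem[LYZ26]{LYZ} Y. Li, L. Yan and W. Zhang, \emph{On the geometry of asymptotically conical Ricci shrinkers (II): strong uniqueness}, arXiv:2610.41345.

\bibitem[LM60]{LM} J.-L. Lions and B. Malgrange, \emph{Sur l'unicit\'e r\'etrograde dans les probl\`emes mixtes paraboliques}, Math. Scand. 8 (1960).

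\bibitem[MM15]{MM} C. Mantegazza and R. M\"uller, \emph{Perelman's entropy functional at Type I singularities of the Ricci flow}, J. Reine Angew. Math. 703 (2015).

\bibitem[Nab10]{Nab} A. Naber, \emph{Noncompact shrinking four solitons with nonnegative curvature}, J. Reine Angew. Math. 645 (2010).

\bibitem[Per02]{Per} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem[Sto22]{Sto} M. Stolarski, \emph{Closed Ricci flows with singularities modeled on asymptotically conical shrinkers}, arXiv:2202.03386.

\bibitem[SX21]{SX} A. Sun and J. Xue, \emph{Initial perturbation of the mean curvature flow for closed limit shrinker} and \emph{Initial perturbation of the mean curvature flow for asymptotical conical limit shrinker}, preprints (2021).

\bibitem[Sz\'e26]{Sz} G. Sz\'ekelyhidi, \emph{Nondegenerate neck pinches along the mean curvature flow}, arXiv:2603.11022.

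\end{thebibliography}
\endgroup
\end{document}
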